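\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title[True complexity in finite abelian groups]{On the Gowers--Wolf conjecture\\ in arbitrary finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gowers and Wolf conjectured that the average along a system of linear forms is controlled by the $U^{s+1}$-norm when the $(s+1)$-th powers of the forms are linearly independent. This is known in the integers and in vector spaces over prime fields, where Manners obtained polynomial bounds. We settle the problem for all finite abelian groups. To a system with independent $(s+1)$-th powers, $s\geq 1$, we attach an explicit integer $N$, and we prove that on every finite abelian group $G$ the average of $1$-bounded functions $f_i$ has modulus at most $|G[N]|\min_i\|f_i\|_{U^{s+1}}^c$. Here $G[N]$ is the $N$-torsion subgroup, and $c>0$ does not depend on $G$. We also show that $N$-torsion is a genuine obstruction. This determines exactly the classes of groups on which a given system is controlled by the $U^{s+1}$-norm, and shows that such control is always polynomial. In particular, control on $\mb{F}_p^n$ implies control on all finite abelian $p$-groups. The proof uses no inverse theorem for the Gowers norms.
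\end{abstract}
\maketitle

\section{Introduction}

\noindent The main purpose of the Gowers norms is to control counts of linear configurations, and a basic problem is to decide which norm is needed for a given configuration. Let $\Phi=(\phi_1,\ldots,\phi_k)$ be a system of linear forms $\phi_i(x)=a_{i1}x_1+\cdots+a_{id}x_d$, with coefficient vectors $a_i\in\mb{Z}^d$. For a finite abelian group $G$ and functions $f_1,\ldots,f_k:G\to\mb{C}$, let
\[
\Lambda_\Phi(f_1,\ldots,f_k):=\mb{E}_{x\in G^d}\,f_1(\phi_1(x))\cdots f_k(\phi_k(x)).
\]

\begin{defn}\label{def:control}
Let $\mc{G}$ be a class of finite abelian groups. We say that the $U^{s+1}$-norm \emph{controls $\Phi$ on $\mc{G}$} if for every $\varepsilon>0$ there is $\delta>0$ with the following property. For every $G\in\mc{G}$ and all $1$-bounded functions $f_1,\ldots,f_k$ on $G$ with $\min_i\|f_i\|_{U^{s+1}}\leq\delta$, we have $|\Lambda_\Phi(f_1,\ldots,f_k)|\leq\varepsilon$.
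\end{defn}

\noindent The least such $s$ is the \emph{true complexity} of $\Phi$ on $\mc{G}$. This notion is due to Gowers and Wolf \cite{GW1}. They worked with a single function, and we use the stronger multilinear version, as in \cite{HL,Man2}. Gowers and Wolf conjectured that the true complexity is the least $s$ for which the powers $\phi_1^{s+1},\ldots,\phi_k^{s+1}$ are linearly independent.

The conjecture has been established in two settings. For $\mb{F}_p^n$ with $p$ fixed, where independence is understood over $\mb{F}_p$, it was proved by Gowers and Wolf \cite{GW2} when $p$ is not too small, and by Hatami, Hatami and Lovett \cite{HHL} in the remaining cases. For the integers and cyclic groups of large prime order, it was proved by Green and Tao \cite{GTreg} under a flag condition, and by Altman \cite{Alt} in general, following a quadratic case in \cite{GW3}. These proofs use inverse theorems for the Gowers norms. The strongest result is the following theorem of Manners \cite[Theorem 1.1.5]{Man2}, which extends his earlier work \cite{Man1} and covers both settings with polynomial bounds.

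\begin{theorem}[Manners]\label{thm:manners}
Let $p$ be a prime, and suppose that the tensor powers $a_1^{\otimes(s+1)},\ldots,a_k^{\otimes(s+1)}$ are linearly independent over $\mb{F}_p$. Then there is $c=c(\Phi)>0$ such that $|\Lambda_\Phi(f_1,\ldots,f_k)|\leq\min_i\|f_i\|_{U^{s+1}}^c$ for all $n$ and all $1$-bounded functions $f_i:\mb{F}_p^n\to\mb{C}$.
\end{theorem}

\noindent These results do not cover groups such as $(\mb{Z}/p^2\mb{Z})^n$, or classes of groups in which both the rank and the exponent are unbounded. Moreover, independence over $\mb{Q}$ cannot be the whole answer in general: the $U^2$-norm does not control $3$-term progressions on $\mb{F}_2^n$. The general form of the problem of Gowers and Wolf is therefore the following.

\begin{question}\label{Q:main}
Given $\Phi$ and $s$, on which classes of finite abelian groups does the $U^{s+1}$-norm control $\Phi$? When it does, is the control polynomial?
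\end{question}

\noindent In this paper we answer this question for every $s\geq1$. The answer involves a single integer.

\begin{defn}\label{def:index}
For $t\geq1$, let $L_t(\Phi)$ be the subgroup of $\mb{Z}^k$ formed by the vectors $(q(a_1),\ldots,q(a_k))$, where $q\in\mb{Z}[X_1,\ldots,X_d]$ is homogeneous of degree $t$. The \emph{$t$-th index} of $\Phi$ is $N_t(\Phi):=[\mb{Z}^k:L_t(\Phi)]\in\mb{N}\cup\{\infty\}$.
\end{defn}

\noindent The entries of $a_i^{\otimes t}$ are the monomials of degree $t$ in $a_i$. Hence $N_t(\Phi)$ is finite if and only if $\phi_1^t,\ldots,\phi_k^t$ are linearly independent over $\mb{Q}$. In that case, a prime $p$ divides $N_t(\Phi)$ if and only if the tensors $a_i^{\otimes t}$ are linearly dependent over $\mb{F}_p$. Writing $G[N]:=\{x\in G:Nx=0\}$, we can state our main result.

\begin{theorem}\label{thm:main}
Let $s\geq1$, suppose that $\phi_1^{s+1},\ldots,\phi_k^{s+1}$ are linearly independent over $\mb{Q}$, and let $N=N_{s+1}(\Phi)$. Then there is $c=c(\Phi,s)>0$ such that, for every finite abelian group $G$ and all $1$-bounded functions $f_1,\ldots,f_k:G\to\mb{C}$,
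\begin{equation}\label{eq:main}
|\Lambda_\Phi(f_1,\ldots,f_k)|\leq|G[N]|\;\min_{i\in[k]}\|f_i\|_{U^{s+1}(G)}^{\,c}.
\end{equation}
\end{theorem}

\noindent In particular, by telescoping, a set $A\subset G$ of density $\alpha$ satisfies
\[
|\Lambda_\Phi(1_A,\ldots,1_A)-\alpha^k|\leq k\,|G[N]|\,\|1_A-\alpha\|_{U^{s+1}}^c.
\]
Some dependence on $|G[N]|$ is necessary, and this yields the full answer to Question \ref{Q:main}.

\begin{theorem}\label{thm:classes}
Let $\Phi$ be any system of integer linear forms, let $s\geq1$, and let $\mc{G}$ be a class of finite abelian groups of unbounded order. The following are equivalent.
\begin{enumerate}
\item The $U^{s+1}$-norm controls $\Phi$ on $\mc{G}$.
\item The index $N=N_{s+1}(\Phi)$ is finite and $\sup_{G\in\mc{G}}|G[N]|<\infty$.
\item There are $C,c>0$ such that $|\Lambda_\Phi(f_1,\ldots,f_k)|\leq C\min_i\|f_i\|_{U^{s+1}}^c$ for every $G\in\mc{G}$ and all $1$-bounded functions $f_i$ on $G$.
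\end{enumerate}
\end{theorem}

\noindent Thus the problem splits along the primary decomposition of $G$, and all that matters about each $p$-component is its rank. We record two consequences.

\begin{corollary}\label{cor:local}
Let $s\geq1$.
\begin{enumerate}
\item Let $\mc{P}$ be a non-empty set of primes. The $U^{s+1}$-norm controls $\Phi$ on the class of all finite abelian groups whose order has its prime factors in $\mc{P}$ if and only if it controls $\Phi$ on $\{\mb{F}_p^n:n\geq1\}$ for each $p\in\mc{P}$.
\item Let $r\geq1$. The $U^{s+1}$-norm controls $\Phi$ on the class of all finite abelian groups generated by $r$ elements if and only if $\phi_1^{s+1},\ldots,\phi_k^{s+1}$ are linearly independent over $\mb{Q}$.
\end{enumerate}
\end{corollary}

\noindent For $3$-term progressions we have $N_2=2$, and we recover the familiar restriction on $2$-torsion. For the system
\[
x,\quad x+z,\quad x+y,\quad x+y+z,\quad x+2y+3z,\quad 2x+3y+6z
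\]
from \cite[Example 1.1.6]{Man2}, which has Cauchy--Schwarz complexity $2$, we have $N_2=30$. So the $U^2$-norm controls this system exactly on the classes in which the $2$-rank, the $3$-rank and the $5$-rank are bounded. These include the groups $(\mb{Z}/49\mb{Z})^n$ and the groups $\mb{Z}/2^n\mb{Z}$.

We do not use inverse theorems. Despite much recent progress, including an inverse theorem for groups of bounded exponent \cite{JST}, quasipolynomial bounds in high characteristic \cite{Mil}, and polynomial bounds for $U^4(\mb{F}_p^n)$ \cite{GP}, they are not available with the strength and generality that \eqref{eq:main} would require. Instead we lower the order of the controlling norm one step at a time. In each step we replace all the functions but one by structured functions, whose top-order part is given by a map that is a Freiman homomorphism in each variable on a dense set. The largeness of $\Lambda_\Phi$ then forces linear relations between these maps. The main point is that the multilinear algebra behind the conjecture can be carried out on these partially defined maps, without extending them and without dividing by any integer.

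Several of the tools are borrowed. The Freiman homomorphisms are extracted by the method of Gowers \cite{Gow}, in the form given for general groups by Green and Tao \cite{GTU3}. Degree lowering by means of dual functions originates in work of Peluse \cite{Pel} and of Peluse and Prendiville \cite{PP}, and the replacement of a function by a dual function is also used by Manners \cite{Man2}. When $G=\mb{F}_p^n$, our argument gives a short proof of Theorem \ref{thm:manners} for $s\geq1$. However, the proof in \cite{Man2} uses only the Cauchy--Schwarz inequality and gives a good explicit exponent, and ours has neither feature.

In Section \ref{sec:reduction} we reduce Theorem \ref{thm:main} to the degree-lowering step. The two ingredients of that step are proved in Sections \ref{sec:structured} and \ref{sec:relations}, and are combined in Section \ref{sec:lowering}. Theorem \ref{thm:classes} and Corollary \ref{cor:local} are proved in Section \ref{sec:classes}.

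\section{Reduction to a degree-lowering step}\label{sec:reduction}

\noindent We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta\in\mb{R}/\mb{Z}$ to $0$. The dual group is $\wh G=\mathrm{Hom}(G,\mb{R}/\mb{Z})$, with pairing $\xi\cdot x$, and $\wh f(\xi)=\mb{E}_xf(x)e(-\xi\cdot x)$. Let $\Delta_hf(x)=f(x+h)\overline{f(x)}$, and for $h\in G^t$ let $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_t}$. Then $\|f\|_{U^t}^{2^t}=\mb{E}_{x\in G,h\in G^t}\Delta_hf(x)$. We denote the standard basis of $\mb{Z}^d$ by $\be_1,\ldots,\be_d$. For $h\in G$ and $v\in\mb{Z}^d$ we put $hv=(v_1h,\ldots,v_dh)\in G^d$.

Let $Y$ be a finite set. A function $u:Y^t\to\mb{C}$ is of \emph{lower order} if it is a product of $1$-bounded functions, each of which is independent of at least one of the $t$ variables. For such $u$ and any $\Theta:Y^t\to\mb{C}$, applying the Cauchy--Schwarz inequality $t$ times gives the box-norm inequality
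\begin{equation}\label{eq:box}
\big|\mb{E}_{y\in Y^t}\Theta(y)u(y)\big|^{2^t}\leq\mb{E}_{y^0,y^1\in Y^t}\prod_{\omega\in\{0,1\}^t}\mc{C}^{|\omega|}\Theta(y^\omega),
\end{equation}
where $y^\omega=(y_1^{\omega_1},\ldots,y_t^{\omega_t})$ and $\mc{C}$ is complex conjugation (see \cite[Appendix B]{GTlin}).

Until the end of Section \ref{sec:lowering} we fix $\Phi$, $s$ and $N$ as in Theorem \ref{thm:main}, and we write $K=|G[N]|$. Given $\delta\in(0,1]$, the notation $X\gtrsim1$ means that $X\geq(\delta/2K)^C$, where $C$ depends only on $\Phi$, $s$ and the order $t$ under consideration. If every prime factor of a non-zero integer $b$ divides $N$, then $b$ divides some power $N^j$, and so
\begin{equation}\label{eq:torsion}
[G:bG]=|G[b]|=|\wh G[b]|\leq K^j.
\end{equation}

Let $\mathrm{P}(t)$ be the following statement.
\begin{quote}
For every finite abelian group $G$, every $\delta\in(0,1]$, and all $1$-bounded functions $f_i$ on $G$ with $|\Lambda_\Phi(f_1,\ldots,f_k)|\geq\delta$, we have $\|f_i\|_{U^t}\gtrsim1$ for every $i\in[k]$.
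\end{quote}

\begin{lemma}\label{lem:start}
The statement $\mathrm{P}(k+s)$ holds.
\end{lemma}

\begin{proposition}\label{prop:lower}
If $t\geq s+1$, then $\mathrm{P}(t+1)$ implies $\mathrm{P}(t)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} using Lemma \ref{lem:start} and Proposition \ref{prop:lower}]
By downward induction, $\mathrm{P}(s+1)$ holds, with some exponent $C>0$. We may assume that $\delta:=|\Lambda_\Phi(f_1,\ldots,f_k)|$ is positive. The average $\Lambda_\Phi$, the Gowers norms and $K$ are all multiplicative under products. Applying $\mathrm{P}(s+1)$ to the functions $f_i^{\otimes r}$ on $G^r$ therefore gives $\|f_i\|_{U^{s+1}}^r\geq(\delta^r/2K^r)^C$. Taking $r$-th roots and letting $r\to\infty$, we obtain $\|f_i\|_{U^{s+1}}\geq(\delta/K)^C$. This is \eqref{eq:main} with $c=1/C$.
\end{proof}

\noindent Our hypotheses are symmetric in the forms, so in proving $\mathrm{P}(t)$ it suffices to treat $f_1$. A change of variables in $\mathrm{GL}_d(\mb{Z})$ affects neither $\Lambda_\Phi$ nor $N$, so we may also assume that
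\begin{equation}\label{eq:normal}
\phi_1(x)=gx_1.
\end{equation}
The independence of the powers is used only through the next lemma.

\begin{lemma}\label{lem:identity}
For each $i\in[k]$, the integer $g_i:=\gcd(a_{i1},\ldots,a_{id})$ divides $N$. In particular $g$ divides $N$. Moreover, there is a divisor $b$ of $N$ with the following property. For every $t\geq s+1$ there are homogeneous polynomials $q_2,\ldots,q_d\in\mb{Z}[X_1,\ldots,X_d]$ of degree $t-1$ such that
\begin{equation}\label{eq:identity}
b\,a_{i1}^t=\sum_{m=2}^da_{im}\,q_m(a_i)\qquad\text{for }2\leq i\leq k.
\end{equation}
\end{lemma}

\begin{proof}
We have $N\mb{Z}^k\subset L_{s+1}(\Phi)$. The $i$-th coordinate of every element of $L_{s+1}(\Phi)$ is a multiple of $g_i$, so $g_i$ divides $N$. Choose $q$ homogeneous of degree $s+1$ with $q(a_1)=N$ and $q(a_i)=0$ for $i\geq2$, and let $b$ be its coefficient of $X_1^{s+1}$. By \eqref{eq:normal} we have $bg^{s+1}=N$. Now write $X_1^{t-s-1}q=bX_1^t-\sum_{m\geq2}X_mq_m$ and evaluate at $a_i$.
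\end{proof}

\noindent We also need to pass from a coset of a subgroup of small index to the whole group.

\begin{lemma}\label{lem:coset}
Let $t\geq2$, $r\in\mb{Z}$ and $y\in G$. Let $f:G\to\mb{C}$, and let $u:G^t\to\mb{C}$ be of lower order. Then
\[
\big|\mb{E}_{h\in G^t}\,f\big(y+r(h_1+\cdots+h_t)\big)u(h)\big|\leq[G:rG]\,\|f\|_{U^t(G)}.
\]
\end{lemma}

\begin{proof}
Let $H=rG$. By \eqref{eq:box}, the left side is at most
\[
\|f(y+\cdot)\|_{U^t(H)}=[G:H]^{(t+1)/2^t}\,\|f1_{y+H}\|_{U^t(G)}.
\]
We have $1_{y+H}(x)=\mb{E}_{\xi\in H^\perp}e(\xi\cdot(x-y))$. Since $t\geq2$, the $U^t$-norm is invariant under multiplication by characters, so the triangle inequality gives $\|f1_{y+H}\|_{U^t}\leq\|f\|_{U^t}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:start}]
This is the usual generalized von Neumann argument. For $i\geq2$ let $r_i=\gcd(a_{i2},\ldots,a_{id})$. If a prime $p$ divides $r_i$, then by \eqref{eq:identity} it divides $b$ or $a_{i1}$, and in the second case it divides $g_i$. In both cases $p$ divides $N$. Hence $r:=r_2\cdots r_k$ is non-zero and all its prime factors divide $N$.

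For $2\leq i\leq k$, since $r_i$ divides $ra_{i1}$, there is $v_i\in\mb{Z}^d$ with first coordinate $r$ and $\phi_i(v_i)=0$. Let $t=k+s$, and put $v_j=r\be_1$ for the other indices $j\in[t]$. In the definition of $\Lambda_\Phi$, replace $x$ by $x+\sum_jh_jv_j$ and average over $h\in G^t$. For some fixed $x$ we obtain
\[
\Big|\mb{E}_{h\in G^t}\,f_1\big(\phi_1(x)+gr(h_1+\cdots+h_t)\big)\prod_{i=2}^kf_i\Big(\phi_i\Big(x+\sum_jh_jv_j\Big)\Big)\Big|\geq\delta.
\]
The $i$-th factor of the product is independent of $h_i$. Lemma \ref{lem:coset} and \eqref{eq:torsion} now give $\|f_1\|_{U^t}\gtrsim1$.
\end{proof}

\section{Structured functions}\label{sec:structured}

\noindent Recall that a map $\xi$ from a set $B\subset G$ to $\wh G$ is a \emph{Freiman homomorphism of order $M$} if $\sum_{j\leq M}\xi(x_j)=\sum_{j\leq M}\xi(x_j')$ whenever $x_j,x_j'\in B$ satisfy $\sum_{j\leq M}x_j=\sum_{j\leq M}x_j'$. The same then holds for sums with fewer than $M$ terms on each side. For $A\subset G^n$, we say that $\xi:G^n\to\wh G$ is \emph{separately Freiman of order $M$ on $A$} if its restriction to the intersection of $A$ with each axis-parallel line is a Freiman homomorphism of order $M$. (Such a line is obtained by fixing all coordinates but one.)

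\begin{defn}\label{def:structured}
Let $t\geq2$ and $n=t-1$. A function $f^*:G\to\mb{C}$ is \emph{$(t,M)$-structured} if
\[
f^*(z)=\mb{E}_{y\in G^t}\;1_A(y_1,\ldots,y_n)\;e\big(\xi(y_1,\ldots,y_n)\cdot y_t\big)\;u_{z-y_1-\cdots-y_t}(y),
\]
where $\xi$ is separately Freiman of order $M$ on $A\subset G^n$, and $u_x:G^t\to\mb{C}$ is of lower order for each $x\in G$.
\end{defn}

\noindent Such functions are $1$-bounded. The next proposition is our substitute for an inverse theorem.

\begin{proposition}\label{prop:structured}
Let $t\geq2$, $M\geq1$ and $0<\eta\leq1/2$. If $F:G\to\mb{C}$ is $1$-bounded and $\|F\|_{U^{t+1}}\geq\eta$, then there is a $(t,M)$-structured function $f^*$ with $\mb{E}_{z\in G}F(z)f^*(z)\geq\eta^{O_{t,M}(1)}$.
\end{proposition}

\noindent It rests on the following lemma, which is essentially contained in \cite{Gow,GTU3}. We include the proof to make clear that the bound is uniform in $G$. We use two standard facts about a finite subset $\Gamma$ of an abelian group (see \cite[Chapters 2 and 6]{TV}), in which $0<\eta\leq1/2$.
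\begin{itemize}
\item The Balog--Szemer\'edi--Gowers theorem: if $\gamma_1+\gamma_2=\gamma_3+\gamma_4$ has at least $\eta|\Gamma|^3$ solutions in $\Gamma$, then some $\Gamma'\subset\Gamma$ satisfies $|\Gamma'|\geq\eta^{O(1)}|\Gamma|$ and $|\Gamma'+\Gamma'|\leq\eta^{-O(1)}|\Gamma'|$.
\item The Pl\"unnecke--Ruzsa inequality: if $|\Gamma+\Gamma|\leq R|\Gamma|$, then the iterated sumsets satisfy $|j\Gamma-j'\Gamma|\leq R^{j+j'}|\Gamma|$.
\end{itemize}

\begin{lemma}\label{lem:freiman}
Let $M\geq1$ and $0<\eta\leq1/2$. Let $F:G\to\mb{C}$ be $1$-bounded, let $B\subset G$ have density at least $\eta$, and suppose that $\xi:G\to\wh G$ satisfies $|\wh{\Delta_hF}(\xi(h))|\geq\eta$ for all $h\in B$. Then $\xi$ is a Freiman homomorphism of order $M$ on some set $B'\subset B$ of density at least $\eta^{O_M(1)}$ in $G$.
\end{lemma}

\begin{proof}
Let $w_v(h)=1_B(h)e(-\xi(h)\cdot v)$. Expanding the square, we have
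\[
\eta^3\leq\mb{E}_h1_B(h)\big|\wh{\Delta_hF}(\xi(h))\big|^2=\mb{E}_v\,\mb{E}_{x,h}\,w_v(h)\,\Delta_vF(x+h)\,\overline{\Delta_vF(x)}.
\]
By Parseval's identity, the inner average has modulus at most $\|\wh{w_v}\|_\infty\leq\|w_v\|_{U^2}$. Hence $\mb{E}_v\|w_v\|_{U^2}^4\geq\eta^{12}$. This says that the graph $\Gamma=\{(h,\xi(h)):h\in B\}$ contains at least $\eta^{12}|G|^3$ additive quadruples. By the two facts above, there is $\Gamma'\subset\Gamma$ with $|\Gamma'|\geq\eta^{O(1)}|G|$ and $|(M+1)\Gamma'-M\Gamma'|\leq\eta^{-O_M(1)}|\Gamma'|$.

Let $W=\{\zeta\in\wh G:(0,\zeta)\in M\Gamma'-M\Gamma'\}$. Since $\Gamma'$ is a graph, the sets $\Gamma'+(0,\zeta)$ with $\zeta\in W$ are disjoint subsets of $(M+1)\Gamma'-M\Gamma'$. Thus $|W|\leq\eta^{-O_M(1)}$.

For $\zeta\neq0$ we have $\mb{E}_x\cos(2\pi\zeta\cdot x)=0$, so $\|\zeta\cdot x\|\geq1/6$ for at least a third of the elements $x\in G$. A greedy choice gives $x_1,\ldots,x_r\in G$, with $r=O_M(\log(1/\eta))$, such that every non-zero $\zeta\in W$ satisfies $\|\zeta\cdot x_\ell\|\geq1/6$ for some $\ell$. Divide $\mb{R}/\mb{Z}$ into $7M$ equal arcs. The projection of $\Gamma'$ to $G$ has a subset $B'$, of size at least $(7M)^{-r}|\Gamma'|\geq\eta^{O_M(1)}|G|$, on which each function $h\mapsto\xi(h)\cdot x_\ell$ takes values in a single arc.

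Suppose that $h_j,h_j'\in B'$ satisfy $\sum_{j\leq M}h_j=\sum_{j\leq M}h_j'$. Then $\zeta=\sum_{j\leq M}(\xi(h_j)-\xi(h_j'))$ lies in $W$, and $\|\zeta\cdot x_\ell\|\leq1/7$ for every $\ell$. Hence $\zeta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structured}]
Let $n=t-1$. We have
\[
\eta^{2^{t+1}}\leq\mb{E}_{h\in G^n}\|\Delta_hF\|_{U^2}^4\leq\mb{E}_{h\in G^n}\|\wh{\Delta_hF}\|_\infty^2.
\]
So there are a set $A_0\subset G^n$ of density at least $\eta^{O_t(1)}$ and a map $\xi:G^n\to\wh G$ with $|\wh{\Delta_hF}(\xi(h))|\geq\eta^{O_t(1)}$ for all $h\in A_0$.

We define $A_0\supset A_1\supset\cdots\supset A_n$ as follows. If $A_{j-1}$ has density $\alpha$, then it has density at least $\alpha/2$ on a proportion at least $\alpha/2$ of the lines in direction $j$. On each such line, apply Lemma \ref{lem:freiman} to the derivative of $F$ along the $n-1$ fixed coordinates. Let $A_j$ be the union of the resulting sets. The Freiman property passes to subsets, so $\xi$ is separately Freiman of order $M$ on $A:=A_n$. This set has density at least $\eta^{O_{t,M}(1)}$. Therefore
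\begin{align*}
\eta^{O_{t,M}(1)}&\leq\mb{E}_{h\in G^n}1_A(h)\big|\wh{\Delta_hF}(\xi(h))\big|^2\\
&=\mb{E}_{x\in G,\,y\in G^t}\,1_A(y_1,\ldots,y_n)\,e\big(-\xi(y_1,\ldots,y_n)\cdot y_t\big)\,\Delta_yF(x).
\end{align*}
Now $\Delta_yF(x)=F(x+y_1+\cdots+y_t)u_x(y)$, where $u_x$ is of lower order. Substituting $z=x+y_1+\cdots+y_t$, we see that the last average is $\mb{E}_zF(z)f^*(z)$, where $f^*$ is the structured function defined by $A$, $-\xi$ and $(u_x)_{x\in G}$.
\end{proof}

\section{Linear relations between separately Freiman maps}\label{sec:relations}

\noindent Fix $t\geq s+1$, and let $n=t-1\geq1$ and $V=G^d$. For $X=(X_1,\ldots,X_n)\in V^n$ we write $\phi_i(X)=(\phi_i(X_1),\ldots,\phi_i(X_n))\in G^n$. For $h\in G^n$ we write $h\be_1=(h_1\be_1,\ldots,h_n\be_1)\in V^n$. A $\wh G$-valued function of $n$ variables is \emph{degenerate} if it is a sum of functions each of which is independent of at least one variable. In particular, constants are degenerate.

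For each $i$, choose a basis of the kernel of $\phi_i:\mb{Z}^d\to\mb{Z}$. Let $M=M(\Phi)\geq1$ be an integer bounding the $\ell^1$-norms of all these basis vectors.

\begin{proposition}\label{prop:relations}
For $2\leq i\leq k$, let $\xi_i:G^n\to\wh G$ be separately Freiman of order $M$ on $A_i\subset G^n$. Define $\theta_1,\ldots,\theta_d:V^n\to\wh G$ by
\begin{equation}\label{eq:theta}
\theta_m(X)=\sum_{i=2}^ka_{im}\,\xi_i(\phi_i(X)).
\end{equation}
Let $S\subset V^n$ have density $\sigma>0$ and satisfy $\phi_i(S)\subset A_i$ for $2\leq i\leq k$. Suppose that each of $\theta_2,\ldots,\theta_d$ agrees on $S$ with a degenerate function. Then there are $w\in V^n$ and a set $B\subset G^n$ of density at least $\sigma^{(2d)^n}/K$ such that
\begin{enumerate}
\item $w+h\be_1\in S$ for all $h\in B$;
\item the map $h\mapsto\theta_1(w+h\be_1)$ agrees on $B$ with a degenerate function on $G^n$.
\end{enumerate}
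\end{proposition}

\noindent To use \eqref{eq:identity}, we need to compare differences of $\xi_i\circ\phi_i$ in the directions $h\be_1,\ldots,h\be_d$, for the same $h$. With a common base point this would require us to find corners in a dense set, which cannot be done with polynomial bounds. We therefore give each direction its own base point.

A \emph{frame} is a tuple $(h;w_1,\ldots,w_d)\in G\times V^d$. Its \emph{points} are the elements $w_m$ and $w_m+h\be_m$ of $V$, for $m\in[d]$. An $n$-tuple of frames is \emph{contained} in $S\subset V^n$ if $(X_1,\ldots,X_n)\in S$ whenever each $X_j$ is a point of the $j$-th frame.

\begin{lemma}\label{lem:frames}
If $S\subset V^n$ has density $\sigma$, then a uniformly random $n$-tuple of frames is contained in $S$ with probability at least $\sigma^{(2d)^n}$.
\end{lemma}

\begin{proof}
Suppose first that $n=1$. The probability is $\mb{E}_{h\in G}\prod_{m=1}^d\rho(h\be_m)$, where
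\[
\rho(v)=\mb{E}_{w\in V}1_S(w)1_S(w+v)=\sum_{\chi\in\wh V}|\wh{1_S}(\chi)|^2e(\chi\cdot v).
\]
Each function $h\mapsto\rho(h\be_m)$ has non-negative Fourier coefficients, and its coefficient at $0$ is at least $\sigma^2$. Hence the average of the product is at least $\sigma^{2d}$.

For general $n$, let $\pi_j$ be the probability of containment when the first $j$ coordinates are random frames and the others are single random points of $V$. Thus $\pi_0=\sigma$. Conditioning on all coordinates except the $j$-th, and applying the case $n=1$ followed by Jensen's inequality, we get $\pi_j\geq\pi_{j-1}^{2d}$. The result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relations}]
Consider an $n$-tuple of frames $(h_j;w_{j,1},\ldots,w_{j,d})$, $j\in[n]$, contained in $S$. For any function $\theta:V^n\to\wh G$, define a homomorphism $D_\theta:(\mb{Z}^d)^{\otimes n}\to\wh G$ on the standard basis by
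\[
D_\theta(\be_{m_1}\otimes\cdots\otimes\be_{m_n})=\sum_{\omega\in\{0,1\}^n}(-1)^{n-|\omega|}\,\theta\Big(\big(w_{j,m_j}+\omega_jh_j\be_{m_j}\big)_{j\in[n]}\Big).
\]
This is additive in $\theta$ and depends only on $\theta|_S$. It vanishes when $\theta$ is independent of some variable. Hence
\begin{equation}\label{eq:Dzero}
D_{\theta_m}=0\qquad\text{for }2\leq m\leq d.
\end{equation}

For $i\geq2$ write $D_i=D_{\xi_i\circ\phi_i}$. Let $\phi_i^{\otimes n}:(\mb{Z}^d)^{\otimes n}\to\mb{Z}$ be the homomorphism sending $v_1\otimes\cdots\otimes v_n$ to $\prod_j\phi_i(v_j)$. We claim that
\begin{equation}\label{eq:kernel}
\ker\phi_i^{\otimes n}\subset\ker D_i.
\end{equation}
Let $r=(r_1,\ldots,r_d)$ be one of the chosen basis vectors of $\ker\phi_i$, and let $j\in[n]$. In $G$ we have
\[
\sum_{m=1}^dr_m\big(\phi_i(w_{j,m}+h_j\be_m)-\phi_i(w_{j,m})\big)=\Big(\sum_{m=1}^dr_ma_{im}\Big)h_j=0.
\]
This can be rearranged as an equality between two sums of $\sum_m|r_m|\leq M$ terms each. For every $j'\neq j$, fix a point $X_{j'}$ of the $j'$-th frame. As $X_j$ runs over the points of the $j$-th frame, $\phi_i(X)$ stays in $A_i$ and on a single line in direction $j$. So the Freiman property gives
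\[
\sum_{m=1}^dr_m\Big(\xi_i(\phi_i(X))\big|_{X_j=w_{j,m}+h_j\be_m}-\xi_i(\phi_i(X))\big|_{X_j=w_{j,m}}\Big)=0.
\]
Taking integer combinations over the choices of the points $X_{j'}$, we deduce that $D_i$ vanishes on every elementary tensor whose $j$-th factor is $r$.

Since $\phi_i\neq0$, the basis of $\ker\phi_i$ extends to a basis of $\mb{Z}^d$ by one vector $v$, and $\phi_i(v)\neq0$. In the induced basis of $(\mb{Z}^d)^{\otimes n}$, every element other than $v^{\otimes n}$ is annihilated by both $D_i$ and $\phi_i^{\otimes n}$. An element of $\ker\phi_i^{\otimes n}$ has coefficient $0$ at $v^{\otimes n}$, so \eqref{eq:kernel} follows.

Now let $b$ and $q_m$ be as in Lemma \ref{lem:identity}. Each $q_m$ has degree $n$. Replacing each of its monomials by a corresponding tensor product of standard basis vectors, we obtain $\tau_m\in(\mb{Z}^d)^{\otimes n}$ with $\phi_i^{\otimes n}(\tau_m)=q_m(a_i)$ for all $i$. By \eqref{eq:identity}, for $i\geq2$ the tensor $ba_{i1}\be_1^{\otimes n}-\sum_{m\geq2}a_{im}\tau_m$ lies in $\ker\phi_i^{\otimes n}$. By \eqref{eq:kernel},
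\[
b\,a_{i1}D_i(\be_1^{\otimes n})=\sum_{m=2}^da_{im}D_i(\tau_m).
\]
Summing over $i\geq2$ and using \eqref{eq:theta} and \eqref{eq:Dzero}, we conclude that
\[
b\,D_{\theta_1}(\be_1^{\otimes n})=\sum_{m=2}^dD_{\theta_m}(\tau_m)=0.
\]

Thus $D_{\theta_1}(\be_1^{\otimes n})\in\wh G[b]$ for every tuple of frames contained in $S$. As $b$ divides $N$, this group has at most $K$ elements. By Lemma \ref{lem:frames} and the pigeonhole principle, we can fix all the base points $w_{j,m}$ and an element $\zeta\in\wh G[b]$ so that the following holds for all $h$ in a set $B\subset G^n$ of density at least $\sigma^{(2d)^n}/K$: the tuple is contained in $S$, and $D_{\theta_1}(\be_1^{\otimes n})=\zeta$.

Let $w=(w_{1,1},\ldots,w_{n,1})$. For $h\in B$ we have $w+h\be_1\in S$ and
\[
\theta_1(w+h\be_1)=\zeta-\sum_{\omega\neq(1,\ldots,1)}(-1)^{n-|\omega|}\,\theta_1\Big(\big(w_{j,1}+\omega_jh_j\be_1\big)_{j\in[n]}\Big).
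\]
The right side is a degenerate function of $h\in G^n$.
\end{proof}

\section{Lowering the degree}\label{sec:lowering}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Assume $\mathrm{P}(t+1)$, and let $n$, $V$ and $M$ be as in Section \ref{sec:relations}. Suppose that $|\Lambda_\Phi(f_1,\ldots,f_k)|\geq\delta$. We must show that $\|f_1\|_{U^t}\gtrsim1$.

\medskip
\noindent\emph{Step 1: replacing $f_2,\ldots,f_k$ by structured functions.}
The image of $\phi_2:V\to G$ is $g_2G$. For $z\in g_2G$, let $F(z)$ be the average of $\prod_{i\neq2}f_i(\phi_i(x))$ over all $x\in V$ with $\phi_2(x)=z$, and let $F=0$ outside $g_2G$. Then $F$ is $1$-bounded, and for every $f:G\to\mb{C}$ we have
\begin{equation}\label{eq:dual}
\Lambda_\Phi(f_1,f,f_3,\ldots,f_k)=\mb{E}_{z\in g_2G}F(z)f(z)=[G:g_2G]\;\mb{E}_{z\in G}F(z)f(z).
\end{equation}
Taking $f=f_2$ and applying the Cauchy--Schwarz inequality, we get $\mb{E}_{z\in g_2G}|F(z)|^2\geq\delta^2$. That is, $\Lambda_\Phi(f_1,\overline F,f_3,\ldots,f_k)\geq\delta^2$. By $\mathrm{P}(t+1)$ it follows that $\|F\|_{U^{t+1}}\gtrsim1$. Proposition \ref{prop:structured} and \eqref{eq:dual} then give a $(t,M)$-structured function $f_2^*$ with $|\Lambda_\Phi(f_1,f_2^*,f_3,\ldots,f_k)|\gtrsim1$.

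We repeat this for the indices $3,\ldots,k$ in turn. Each step changes only one function, so we end with $(t,M)$-structured functions $f_2^*,\ldots,f_k^*$ such that
\begin{equation}\label{eq:allstar}
|\Lambda_\Phi(f_1,f_2^*,\ldots,f_k^*)|\gtrsim1.
\end{equation}

\medskip
\noindent\emph{Step 2: isolating the top-order parts.}
In \eqref{eq:allstar}, write the variable of averaging as $X_0+X_1+\cdots+X_t$, with the $X_j$ independent and uniform in $V$. Expand each $f_i^*$ as in Definition \ref{def:structured}, with data $A_i$, $\xi_i$ and $u^{(i)}$. In this expansion substitute $y_j=\phi_i(X_j)+\alpha_{ij}$ for $j\in[t]$, with the $\alpha_{ij}$ independent and uniform in $G$. The subscript of $u^{(i)}$ becomes $\phi_i(X_0)-\sum_j\alpha_{ij}$, which does not involve $X_1,\ldots,X_t$.

Fix $X_0$ and all the $\alpha_{ij}$ so that the average over $X_1,\ldots,X_t$ still has modulus $\gtrsim1$. The factors $u^{(i)}$ are now functions of lower order on $V^t$. So are the factors $e(\xi_i(y_1,\ldots,y_n)\cdot\alpha_{it})$, since they do not involve $X_t$. We absorb the shifts $(\alpha_{i1},\ldots,\alpha_{in})$ by translating $A_i$ and $\xi_i$, which preserves the Freiman property.

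Write $X=(X_1,\ldots,X_n)$ and $x=X_t=(x_1,\ldots,x_d)$. Let $f=f_1(\phi_1(X_0)+\cdot)$, and define $\theta_m$ by \eqref{eq:theta}. Then $\sum_{i\geq2}\xi_i(\phi_i(X))\cdot\phi_i(x)=\sum_m\theta_m(X)\cdot x_m$. So we have shown that $|\mb{E}_{X,x}\Theta(X,x)u(X,x)|\gtrsim1$ for some $u$ of lower order on $V^t$, where
\[
\Theta(X,x)=f\big(\phi_1(X_1+\cdots+X_n)+gx_1\big)\;e\Big(\sum_{m=1}^d\theta_m(X)\cdot x_m\Big)\prod_{i=2}^k1_{A_i}(\phi_i(X)).
\]
By \eqref{eq:box},
\[
\mb{E}_{X^0,X^1\in V^n}\Big|\mb{E}_{x\in V}\prod_{\omega\in\{0,1\}^n}\mc{C}^{|\omega|}\Theta(X^\omega,x)\Big|^2\gtrsim1.
\]
Hence we can fix $X^1$, a number $\kappa\gtrsim1$, and a set $S\subset V^n$ of density at least $\kappa$, such that the inner average has modulus at least $\kappa$ whenever $X^0\in S$.

\medskip
\noindent\emph{Step 3: the relations.}
Let $X=X^0\in S$. All the indicator functions in the inner average are then equal to $1$. In particular $\phi_i(S)\subset A_i$ for $i\geq2$. For $\omega\neq0$, the point $X^\omega$ is independent of at least one $X_j$. Separating the term $\omega=0$ from the others, we find that for all $X\in S$,
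\begin{equation}\label{eq:onS}
\Big|\mb{E}_{x\in V}\,f\big(\phi_1(X_1+\cdots+X_n)+gx_1\big)\,R(X,x_1)\,e\Big(\sum_{m=1}^d\big(\theta_m(X)-\theta_m'(X)\big)\cdot x_m\Big)\Big|\geq\kappa.
\end{equation}
Here $\theta_m'(X)=-\sum_{\omega\neq0}(-1)^{|\omega|}\theta_m(X^\omega)$ is degenerate. The function $R$ is the product of the values of $f$ or $\overline f$ coming from the terms $\omega\neq0$, so it is a product of $1$-bounded functions each independent of some $X_j$.

The variables $x_2,\ldots,x_d$ occur in \eqref{eq:onS} only in the character. Since $\kappa>0$, it follows that $\theta_m=\theta_m'$ on $S$ for $2\leq m\leq d$. We may therefore apply Proposition \ref{prop:relations}. It gives $w\in V^n$ and a set $B\subset G^n$ of density $\beta\gtrsim1$ with $w+h\be_1\in S$ for all $h\in B$. Moreover, the map $h\mapsto(\theta_1-\theta_1')(w+h\be_1)$ agrees on $B$ with a degenerate function $\theta'':G^n\to\wh G$.

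Let $y=\phi_1(w_1+\cdots+w_n)$. Setting $X=w+h\be_1$ in \eqref{eq:onS} and renaming $x_1$ as $h_t$, we obtain, for every $h\in B$,
\[
\Big|\mb{E}_{h_t\in G}\,f\big(y+g(h_1+\cdots+h_t)\big)\,R(w+h\be_1,h_t)\,e\big(\theta''(h)\cdot h_t\big)\Big|\geq\kappa.
\]
The last two factors are functions of lower order on $G^t$. Multiply by a $1$-bounded function of $h=(h_1,\ldots,h_n)$ that vanishes outside $B$ and makes this average positive on $B$. That function is also of lower order on $G^t$. Averaging over $h$ and applying Lemma \ref{lem:coset}, we get
\[
\kappa\beta\leq[G:gG]\,\|f\|_{U^t}\leq K\|f_1\|_{U^t}.
\]
Hence $\|f_1\|_{U^t}\gtrsim1$, as required.
\end{proof}

\noindent This completes the proof of Theorem \ref{thm:main}.

\section{The classes of groups on which control holds}\label{sec:classes}

\noindent The counterexamples needed for Theorem \ref{thm:classes} are polynomial phases, as in \cite{GW1}.

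\begin{proof}[Proof of Theorem \ref{thm:classes}]
Theorem \ref{thm:main} shows that (2) implies (3), and clearly (3) implies (1). Suppose that (2) fails, and let $t=s+1$. We shall find unimodular functions on groups in $\mc{G}$ with $\Lambda_\Phi=1$ and $\min_i\|f_i\|_{U^t}$ arbitrarily small. Both $\Lambda_\Phi$ and the Gowers norms are preserved by pulling back along surjective homomorphisms, so it suffices to work on quotients of groups in $\mc{G}$.

Suppose first that there is a prime $p$ such that $|G[p]|$ is unbounded on $\mc{G}$, and such that either $N=\infty$ or $p$ divides $N$. Then $\mb{Z}^k/L_t(\Phi)$ has a quotient of order $p$. So there is a non-zero $\lambda\in\mb{F}_p^k$ with $\sum_i\lambda_ia_i^{\otimes t}=0$ over $\mb{F}_p$. For every $r$, the group $(\mb{F}_p^r)^t$ is a quotient of a group in $\mc{G}$. On it, consider the multilinear form
\[
P(z^{(1)},\ldots,z^{(t)})=\sum_{\ell=1}^rz_\ell^{(1)}\cdots z_\ell^{(t)},
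\]
and let $f_i=e(\lambda_iP/p)$. By multilinearity, $\sum_i\lambda_iP(\phi_i(x))=0$ for all $x$, so $\Lambda_\Phi=1$. If $\lambda_i\neq0$, then $\|f_i\|_{U^t}=\rho^r$, where $\rho$ is the $U^t(\mb{F}_p^t)$-norm of $e(\lambda_iz_1\cdots z_t/p)$. The derivative of this function along the $t$ coordinate directions is $e(\lambda_i/p)\neq1$, so $\rho<1$. Thus (1) fails.

Now suppose that there is no such prime. If $N$ were finite, then $|G[p]|$ would be bounded for each $p$ dividing $N$, and (2) would hold. So $N=\infty$, and $|G[p]|$ is bounded on $\mc{G}$ for each prime $p$. Since the orders of the groups in $\mc{G}$ are unbounded, so are their exponents. Hence they have cyclic quotients $\mb{Z}/Q\mb{Z}$ with $Q$ arbitrarily large.

Choose a non-zero $\lambda\in\mb{Z}^k$ with $\sum_i\lambda_i\phi_i^t=0$, and let $f_i(z)=e(\lambda_iz^t/Q)$. Again $\Lambda_\Phi=1$. Fix $i$ with $\lambda_i\neq0$, and let $Q'=Q/\gcd(Q,t!\lambda_i)$. Then
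\[
\|f_i\|_{U^t}^{2^t}=\mb{E}_h\,e(t!\lambda_ih_1\cdots h_t/Q)=\mb{P}\big(Q'\text{ divides }h_1\cdots h_s\big).
\]
If $Q'$ divides $h_1\cdots h_s$, then $\gcd(h_j,Q')\geq Q'^{1/s}$ for some $j$. So the probability is at most $s\,\tau(Q')Q'^{-1/s}$, where $\tau$ is the divisor function. This tends to $0$ as $Q\to\infty$, so (1) fails again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $N=N_{s+1}(\Phi)$. By Theorem \ref{thm:classes}, each of the two conditions in (1) holds if and only if $N$ is finite and has no prime factor in $\mc{P}$. For (2), note that if $N$ is finite and $G$ is generated by $r$ elements, then $|G[N]|\leq N^r$.
\end{proof}

\begin{remark}
The assumption $s\geq1$ is needed in Theorem \ref{thm:main}. The single form $2x$ has $N_1=2$. On a cyclic group of even order, the function $f(x)=(-1)^x$ satisfies $\mb{E}_xf(2x)=1$ and $\|f\|_{U^1}=0$.
\end{remark}

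\section{Final remarks and open questions}

\noindent Definition \ref{def:control} treats all the functions alike. One can also ask for the least norm that controls a single given function $f_i$. Hatami and Lovett \cite{HL} studied this asymmetric problem on $\mb{F}_p^n$, and Manners conjectured a polynomial bound for it \cite[Conjecture 1.1.7]{Man2}. Our argument does not address it, because Step 1 in Section \ref{sec:lowering} needs $U^{t+1}$-control of all the other functions.

\begin{question}
Suppose that $s\geq1$ and that $\phi_1^{s+1}$ is not in the rational span of $\phi_2^{s+1},\ldots,\phi_k^{s+1}$. On which classes of finite abelian groups is $\Lambda_\Phi(f_1,\ldots,f_k)$ controlled by $\|f_1\|_{U^{s+1}}$?
\end{question}

\noindent The exponent in Theorem \ref{thm:main} must depend on the coefficients of $\Phi$, already for cyclic groups of prime order \cite{Man1}. If the coefficients are at most $L$ in absolute value, then the exponent in \cite[Theorem 1.1.5]{Man2} is at least $(\log10L)^{-O_k(1)}$. In our proof the coefficients enter through the order $M$ of the Freiman homomorphisms and through \eqref{eq:torsion}, and we have not tried to optimize this dependence.

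\begin{question}
Does \eqref{eq:main} hold for all finite abelian groups with $c\geq(\log10L)^{-O_{k,s}(1)}$?
\end{question}

\end{document}
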